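# Brownian Motion from Dependent Data: An All-Orders Invariance Principle and Its Optimal Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a randomized algorithm that turns a weakly dependent time series of length $T$, with unknown law and unknown mean, into a Brownian motion with a reported covariance. Given that covariance, the output has the true mean as its drift, up to a total variation error smaller than every power of $T$. It stays within $T^{1/3+\epsilon}$ of the partial sums. The exponent $1/3$ is optimal: at distance $cT^{1/3}$, no algorithm improves on the error $T^{-1/2}$. The observations may be entire moment functions, and no Cramér, Markov or identification condition is needed. In fixed dimension the cost is linear in $T$. Every procedure that is exact in the Gaussian limit experiment thus becomes accurate to all orders, including tests under weak identification and tests for structural breaks. We also construct an efficient GMM estimator that is normal to any prescribed order.

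## 1. Introduction

Confidence regions in moment condition models usually rest on a normal approximation, and serial dependence can make that approximation poor. The standard remedy is the block bootstrap of Künsch (1989). For studentized means, Götze and Künsch (1996) reduce the error from $T^{-1/2}$ to $T^{-3/4+\epsilon}$. Hall and Horowitz (1996), Andrews (2002) and Inoue and Shintani (2006) obtain refinements for the generalized method of moments (GMM). Horowitz (2003) reaches $T^{-1+\epsilon}$ for one-sided tests under a Markov assumption. La Vecchia, Moor and Scaillet (2020, henceforth LMS) address the computational cost. They resample smoothed moment indicators without re-estimating the model, and state an error $o_p(T^{-1/2})$.

These refinements share three limitations. They gain a fixed power of $T$. They rely on Edgeworth expansions, and so on conditions like the conditional Cramér condition of Götze and Hipp (1983). Finally, each concerns one smooth, asymptotically pivotal statistic. The last limitation is visible in LMS: their regions can be disconnected, the elliptical version loses the guarantee, and subvectors require conservative projection. It matters even more for nonregular problems. Many of those have exact solutions in a Gaussian limit experiment with known covariance (Andrews, 1993; Moreira, 2003; Müller, 2011; Andrews and Mikusheva, 2016), but the link between that experiment and the data is only a first-order limit.

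We make the link accurate to all orders. Our Fast Gaussian Reduction (FGR) computes from the data an observation of the limit experiment itself, so that all statistics are corrected at once (Theorem 1). The price is a relative perturbation of order nearly $T^{-1/6}$ in the path and $T^{-1/3}$ in the covariance. Theorem 2 shows that neither exponent can be improved. Theorem 3 extends the construction to the efficient GMM estimator.

The closest results are of three kinds.

- Strong approximations (Komlós, Major and Tusnády, 1975; Berkes, Liu and Wu, 2014) give closer couplings. Their Brownian motion depends on the unknown law, so it cannot be used for inference.
- Asymptotic equivalence (Nussbaum, 1996; Ray and Schmidt-Hieber, 2018) uses computable randomizations, with polynomial error, for independent data. Lou, Bresler and Pananjady (2024) obtain very accurate reductions between location models with *known* noise laws. We share their strategy of finding an exact signed kernel and sampling from it by rejection.
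- For a single mean, Nasari (2016) reduces skewness by randomization, and Martinez-Taboada and Ramdas (2026) give valid, efficient intervals for bounded martingale data. Jirak and Wu (2026) obtain the rate $T^{-1/2}$ for studentized sums under weak dependence.

We also borrow the Poisson product estimator (Wagner, 1987; Beskos et al., 2006) and Taylor corrections built on separate subsamples (Koltchinskii and Li, 2023). We know of no published coupling with the properties of Theorem 1. Our proofs use no result of LMS.

Section 2 presents the algorithm, Section 3 the theory, and Section 4 its use. The Appendix contains the proofs.

## 2. FGR methodology

### 2.1 The idea in the univariate case

Let $\xi_1,\xi_2,\dots$ be independent with unknown common mean $\mu$. One may think of averages over well separated blocks. Fix $v>0$ and let $N$ be an independent Poisson variable with mean $K$. Then

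$$
\mathbb E\Big[e^{-t^2v/2}\prod_{k\le N}(1+it\xi_k/K)\Big]=e^{it\mu-t^2v/2}.
$$

The inverse Fourier transform of the bracket is therefore a computable signed density whose expectation is exactly the $N(\mu,v)$ density. If it were nonnegative, one draw from it would be exactly normal, whatever the law of the $\xi_k$.

Its variance is $v-\sum_k\xi_k^2/K^2$. Call this $\eta$ in standardized units. The density must also offset a third cumulant of order $T^{-1/2}$, so near-positivity is plausible only when $\eta^{3/2}\gg T^{-1/2}$. This is the origin of the exponent $1/3$. We prove that just above this threshold the negative part is negligible, in any dimension.

### 2.2 Multivariate and functional moment indicators

The observations $X_1,\dots,X_T$ lie in a separable Hilbert space $H$ with norm $|\cdot|$. We write $\mu=\mathbb EX_t$, $S_t=X_1+\dots+X_t$, and $\Sigma$ for the long-run covariance. Tensors carry the Hilbert–Schmidt norm, also written $|\cdot|$, and $\|\cdot\|$ is the operator norm.

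Gaussian vectors take values in a separable Banach space $B\supset H$ in which the standard Gaussian series of $H$ converges (an abstract Wiener space). For $h\in H$, the pairing $\langle h,\cdot\rangle$ extends almost surely to such vectors. If $H=\mathbb R^r$, take $B=H$. For a moment function $g_t(\beta)\in\mathbb R^r$, with $\beta$ in a closed ball $\mathcal B\subset\mathbb R^p$, take $X_t=g_t(\cdot)$, let $H$ be a Sobolev space of order above $p/2$, and let $B$ be the space of continuous functions.

Fix $\epsilon\in(0,1/6)$ and set

$$
b=\lceil T^{1/3}\rceil,\quad q=\lceil T^{\epsilon/2}\rceil,\quad \eta=q/b,\quad n_0=\lceil\eta T\rceil,
$$
$$
\bar K=\Big\lfloor\frac{T-n_0}{b+q}\Big\rfloor,\quad K=\lfloor(1-\eta)\bar K\rfloor,\quad \omega=\frac T{Kb}.
$$

The first $n_0$ observations form a pilot sample with mean $\hat\mu$. With $\ell=\lceil q^{1/4}\rceil$, let $\hat\Sigma$ be the positive part of

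$$
n_0^{-1}\sum_{s,t\le n_0,\ |s-t|\le\ell}(X_s-\hat\mu)\otimes(X_t-\hat\mu).
$$

After the pilot, we alternate gaps of length $q$ and blocks of length $b$. With $\bar X_k$ the mean of block $k$, the inputs of the algorithm are

$$
y_k=(T/K)^{1/2}(\bar X_k-\hat\mu),\qquad \hat\Gamma=\omega\hat\Sigma. \tag{1}
$$

Let $J=\lceil\log_2(1/\eta)\rceil$. Let $h_0=1,h_1,\dots,h_{2^J-1}$ be the orthonormal Haar functions on $[0,1]$, and let $1/\lambda_j$ be the length of the support of $h_j$. The vector $\varphi(s)=(h_j(s)/\sqrt{\lambda_j})_j$ has $J+1$ nonzero entries, each $\pm1$. Put

$$
\hat V=\hat\Gamma+3\eta I,\qquad D_j=\frac{\hat\Gamma}{\eta\lambda_j}+3I,\qquad D=\operatorname{diag}(D_j).
$$

**Algorithm 1.**

1. Draw the arrival times $\tau_1<\dots<\tau_N$ of a Poisson process of rate $K$ on $[0,1]$. In $H^{2^J}$, form $a_k=(K\eta)^{-1/2}\varphi(\tau_k)\otimes y_k$, $A=\sum_ka_k$, $Q=\sum_ka_k^{\otimes2}$, and
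$$
F(z)=\prod_{k}(1+\langle a_k,z\rangle)\exp\big(-\langle a_k,z\rangle+\tfrac12\langle a_k,z\rangle^2\big). \tag{2}
$$
The pairing is extended linearly to complex $z$.
2. Draw independent standard Gaussian vectors $Z,Z'$. Accept $Z$ with probability $\frac12\operatorname{Re}F(Z+iZ')$, clipped to $[0,1]$. Repeat until acceptance, at most $q$ times.
3. Set $\zeta=A+Z+Z''$, with an independent $Z''\sim N(0,D-Q-I)$.
4. Set $\chi_j=\hat V^{1/2}D_j^{-1/2}\zeta_j$ and $Y(s)=\sum_j\chi_j\int_0^sh_j$ at the multiples $s$ of $2^{-J}$. Join these points by independent Brownian bridges with covariance $\hat V$.

If $N>\bar K$, if $D-Q-I$ is not positive semidefinite, or if no draw is accepted, return $Y=0$.

The output of FGR is $\hat V$ together with the path

$$
W(t)=t\hat\mu+\sqrt T\,Y(t/T),\qquad 0\le t\le T.
$$

### 2.3 The over-identified GMM estimator

Suppose now that $X_t=g_t(\cdot)$ and $\mu(\beta_0)=0$. Fix an integer $\nu\ge1$. For an operator $V$ on $H$, write $V(\beta,\beta')$ for its $r\times r$ covariance function. Let $\tilde\beta$ minimize $|\hat\mu(\beta)|$, and put

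$$
\hat G=\partial\hat\mu(\tilde\beta),\qquad\hat\Omega=\hat\Sigma(\tilde\beta,\tilde\beta),\qquad \hat\Lambda=(\hat G^\top\hat\Omega^{-1}\hat G)^{-1}\hat G^\top\hat\Omega^{-1}.
$$

Let $\mathcal Jf$ be the Taylor polynomial of degree $\nu$ of $f$ at $\tilde\beta$, in the variable $x=\beta-\tilde\beta$. Let $P^*=\mathcal J\hat\mu-\hat\mu(\tilde\beta)$. For a polynomial $P$ near $P^*$, let $\Psi(P)$ be the root near zero of $\hat\Lambda P(x)=0$. Let $\Psi_i$ be the $i$th derivative of $\Psi$ at $P^*$, divided by $i!$. In particular, $\Psi_1[P]=-\hat\Lambda P(0)$.

Inside block $k$, take $\nu$ successive sub-blocks of length $\lfloor b/(2\nu)\rfloor$, separated by gaps of that length, with means $\bar X_{k,1},\dots,\bar X_{k,\nu}$. Run Algorithm 1 in $\mathbb R^p$ with $\hat\Gamma=\omega(\hat G^\top\hat\Omega^{-1}\hat G)^{-1}$ and

$$
y_k=(T/K)^{1/2}\Big\{-\hat\Lambda\bar X_k(\tilde\beta)+\sum_{i=2}^\nu\Psi_i[\mathcal J\bar X_{k,1}-P^*,\dots,\mathcal J\bar X_{k,i}-P^*]\Big\}. \tag{3}
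$$

Report $\hat V$ and $\beta^*=\tilde\beta+Y(1)/\sqrt T$. If a required inverse does not exist, report a fixed default.

## 3. Theory

We write $\|\cdot\|_n$ for the $L^n$ norm. A quantity is *negligible* if it is $O(T^{-n})$ for every $n$. All bounds are uniform over the laws that satisfy the assumptions with given constants $C_n$.

**Assumption 1.** $(X_t)_{t\in\mathbb Z}$ is strictly stationary, and $\|X_0-\mu\|_n\le C_n$ for all $n\ge1$.

**Assumption 2.** There are sigma-fields $(\mathcal D_t)$ with strong mixing coefficients $\alpha(m)$. Writing $\mathcal D_s^t=\sigma(\mathcal D_s,\dots,\mathcal D_t)$, each $X_t$ is $\mathcal D_{-\infty}^t$-measurable, and for all $t$ and all $m,n\ge1$,

$$
\alpha(m)+\|X_t-\mathbb E[X_t\mid\mathcal D_{t-m}^t]\|_2\le C_nm^{-n}.
$$

The choice $\mathcal D_t=\sigma(X_t)$ gives ordinary strong mixing. The least squares moments of a stable autoregression are also covered when the i.i.d. innovations have all moments, even if they are discrete. The covariance $\Sigma$ may be singular. For any prescribed order of accuracy, the proofs use only finitely many of the $C_n$.

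Let $W^\circ$ be, conditionally on $\hat V$, a Brownian motion with drift $\mu$ and covariance $\hat V$. Define

$$
\Delta_T=d_{TV}\big((\hat V,W),(\hat V,W^\circ)\big).
$$

**Theorem 1.** *Under Assumptions 1 and 2, $\Delta_T$ is negligible. Outside an event of negligible probability,*

$$
\max_{t=1,\dots,T}\|W(t)-S_t\|_B\le T^{1/3+\epsilon},\qquad \|\hat V-\Sigma\|\le T^{-1/3+\epsilon}.
$$

Both exponents are optimal, even for independent scalar data and for the endpoint of the path alone.

**Theorem 2.** *Let the $X_t$ be i.i.d. exponential with unknown mean $\mu\in[1,e]$. Consider any randomized procedure returning $\hat V\ge0$ and $W(T)$. Let $\Delta_T$ be the supremum over $\mu$ of the distance between $(\hat V,W(T))$ and $(\hat V,W^\circ(T))$.*

*(i) There is an absolute constant $c>0$ such that, for all large $T$,*

$$
\Delta_T+\sup_\mu\mathbb P\big(|W(T)-S_T|>cT^{1/3}\big)\ge cT^{-1/2}.
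$$

*(ii) If $\Delta_T=o(T^{-1/3})$, then for some $\mu$, $T^{1/3}(\hat V-\Sigma)$ does not tend to zero in probability.*

The transition is abrupt. At distance $cT^{1/3}$, the error cannot fall below the order of the central limit theorem. At distance $T^{1/3+\epsilon}$, it falls below every power of $T$.

**Assumption 3.** $H$ embeds continuously in $C^{\nu+1}(\mathcal B;\mathbb R^r)$, $|\mu|\le C_0$ and $\mu(\beta_0)=0$. The point $\beta_0$ is at distance at least $1/C_0$ from the boundary of $\mathcal B$. Moreover, $|\mu(\beta)|\ge|\beta-\beta_0|/C_0$ on $\mathcal B$, and $\Omega=\Sigma(\beta_0,\beta_0)\succeq I/C_0$.

Put $G=\partial\mu(\beta_0)$, $V_0=(G^\top\Omega^{-1}G)^{-1}$ and $\Lambda=V_0G^\top\Omega^{-1}$.

**Theorem 3.** *Under Assumptions 1–3, the estimator of Section 2.3 satisfies*

$$
d_{TV}\big((\hat V,\sqrt T(\beta^*-\beta_0)),\ (\hat V,\hat V^{1/2}\mathcal N)\big)=O(T^{-(2\nu-1)/6}),
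$$

*where $\mathcal N\sim N(0,I_p)$ is independent of $\hat V$. Outside an event of negligible probability, $\|\hat V-V_0\|\le T^{-1/3+\epsilon}$ and*

$$
\Big|\sqrt T(\beta^*-\beta_0)+\Lambda T^{-1/2}\sum_{t\le T}g_t(\beta_0)\Big|\le T^{-1/6+\epsilon}.
$$

Thus $\beta^*$ is first-order equivalent to efficient GMM. The choice $\nu=4$ already gives an error $o(T^{-1})$.

**Corollary 4.** *Under Assumptions 1 and 2, take any measurable decision rule and any loss with values in $[0,1]$. Let $R(\mu,V)$ be the risk of the rule when it observes $V$ and a Brownian motion with drift $\mu$ and covariance $V$. Applied to $(\hat V,W)$, the rule has risk within $\Delta_T$ of $\mathbb E\,R(\mu,\hat V)$. In particular, a Gaussian test or confidence set that is exact for every known $V$ has negligible error.*

This follows from Theorem 1 and the definition of total variation.

## 4. Implementation aspects

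### 4.1 Computational cost

In fixed dimension, FGR takes $O(T)$ arithmetic operations and random draws. The pilot and the block means cost $O(T)$. Step 3 factors a matrix of order $O(T^{1/3})$. Each trial in Step 2 costs $O(T^{2/3}\log T)$, and about two trials are needed. For GMM there is one optimization, on the pilot sample.

### 4.2 Ellipsoids, intervals and confidence distributions

By Theorem 3, every Wald ellipsoid formed from $(\beta^*,\hat V)$, for $\beta_0$ or a subvector, has coverage error $O(T^{-(2\nu-1)/6})$ at all levels. The same holds for one-sided intervals and for the confidence distribution $x\mapsto\Phi(\sqrt T(x-\beta_1^*)/\hat V_{11}^{1/2})$. Connectedness and subvector inference therefore cost no accuracy.

### 4.3 Nonregular problems

The process $W(T)/\sqrt T$ realizes the limit problem of Andrews and Mikusheva (2016), with known covariance function $\hat V(\beta,\beta')$. Their conditional quasi-likelihood ratio test, randomized at ties, is exactly similar there. Its size error under FGR is therefore negligible, uniformly over all strengths of identification.

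Likewise, the sup-Wald statistic for a break in the mean, computed from $(\hat V,W)$, has its limiting null law up to a negligible error. Gaussian tests of moment inequalities keep their level to the same accuracy. By Theorem 1, statistics that are continuous in the normalized path and the covariance keep their first-order behavior.

The guarantees average over the random seed, which must be drawn once. They are asymptotic, and we make no claim about a particular sample size. Theorem 2 concerns procedures that deliver a Gaussian observation; it does not say that one prespecified test must pay the same price.

## Appendix: Proofs

Section A.1 controls the negative part of the signed density. Section A.2 analyzes Algorithm 1 for general inputs. Sections A.3–A.5 prove the theorems.

We write $U\prec r$ if $\|U\|_n=O(T^\delta r)$ for all $n$ and all $\delta>0$, uniformly in any running index. This relation is preserved by products, conditional expectations and maxima of polynomially many terms. It implies that $\mathbb P(|U|>T^\delta r)$ is negligible. Throughout, $T$ is large, and

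$$
K\asymp b^2,\qquad K\eta\asymp bq,\qquad n_0\asymp qb^2,\qquad\omega=1+O(\eta).
$$

We use four standard facts. For the Gaussian ones, see Bogachev (1998).

- **(F1)** Hilbert-valued martingale differences satisfy $\|\sum d_k\|_n\le C(\sum\|d_k\|_n^2)^{1/2}$ for $n\ge2$ (Burkholder's inequality).
- **(F2)** If Hilbert-valued $U,U'$ are measurable for sigma-fields with mixing coefficient $\alpha$, then $|\mathbb E\langle U,U'\rangle-\langle\mathbb EU,\mathbb EU'\rangle|\le C\alpha^{1/t}\|U\|_r\|U'\|_s$ for $r,s,t>1$ with $1/r+1/s+1/t=1$ (Dehling and Philipp, 1982).
- **(F3)** For Gaussian polynomials of bounded degree, all $L^n$ norms are equivalent, with dimension-free constants. If $U\sim N(0,V)$, every $L^n$ norm of $\|U\|_B$ is at most $C\|V\|^{1/2}$.
- **(F4)** If $\gamma$ is the standard Gaussian measure and $\gamma(\mathcal T)=\Phi(t_0)$, then $\gamma\{\operatorname{dist}(\cdot,\mathcal T)>t\}\le1-\Phi(t_0+t)$ (Gaussian isoperimetry).

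### A.1. The signed density is almost positive

For vectors $a_1,\dots,a_m$ in a Euclidean space, define $F$ by (2) and put

$$
\Theta(a_1,\dots,a_m)=\Big|\sum a_k^{\otimes3}\Big|+\Big|\sum|a_k|^2a_k\Big|+\sum|a_k|^4.
$$

Let $\rho\gamma$ be the signed measure with Fourier transform $e^{-|t|^2/2}F(it)$. It has total mass one. Let $\tilde\rho(x)$ be the expectation of $\operatorname{Re}F(x+iZ')$ clipped to $[0,2]$.

**Lemma 5.** *There is an absolute $\Theta_0>0$ such that, if $\Theta\le\Theta_0$, then $\int|\rho-\tilde\rho|\,d\gamma\le C\Theta^n$ for every $n$. The constant depends only on $n$.*

*Proof.* The Fourier transform is a polynomial times a Gaussian function. Shifting the contour of the inversion integral by any real vector $y$ gives

$$
\rho(x)=e^{|x-y|^2/2}\,\mathbb E\big[e^{i\langle Z',y-x\rangle}F(y+iZ')\big]. \tag{4}
$$

Write $u_k=\langle a_k,y\rangle$ and

$$
\Pi(y)=\Big|\sum u_ka_k^{\otimes2}\Big|^2+\Big(\sum u_k|a_k|^2\Big)^2+\Big(\sum u_k^2|a_k|^2\Big)^2+\Big(\sum u_k^3\Big)^2+\Big(\sum u_k^4\Big)^2.
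$$

Under $\gamma$, the first two terms have means $|\sum a_k^{\otimes3}|^2$ and $|\sum|a_k|^2a_k|^2$. The fourth has mean $6|\sum a_k^{\otimes3}|^2+9|\sum|a_k|^2a_k|^2$. The other two have means at most $C(\sum|a_k|^4)^2$, by Minkowski's inequality. By (F3), the closed set $\mathcal T=\{\Pi\le c_0^2\}$ satisfies $\gamma(\mathcal T^c)\le C\Theta^n$. Here $c_0$ is a small absolute constant.

For $y\in\mathcal T$ we have $\max|u_k|\le1/2$. The inequality $1+x\le e^x$ gives

$$
|F(y+iw)|^2=F(y)^2\prod_k\Big(1+\frac{\langle a_k,w\rangle^2}{(1+u_k)^2}\Big)e^{-\langle a_k,w\rangle^2}\le F(y)^2e^{\langle w,Rw\rangle},
$$

where $R=\sum_k\{(1+u_k)^{-2}-1\}a_k^{\otimes2}$. The coefficient in braces is $-2u_k+O(u_k^2)$, so $|\operatorname{tr}R|+|R|\le Cc_0$. Also $\log F(y)=\frac13\sum u_k^3+O(\sum u_k^4)=O(c_0)$. For small $c_0$, therefore,

$$
\mathbb E|F(y+iZ')|^2\le F(y)^2\det(I-2R)^{-1/2}\le F(y)^2e^{\operatorname{tr}R+2|R|^2}\le4. \tag{5}
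$$

For $z=Z+iZ'$, the variables $\sum\langle a_k,z\rangle^3$ and $\sum|\langle a_k,z\rangle|^4$ have $L^2$ norms $O(\Theta)$. The same expansion of $\log F$, with (F3), gives $\mathbb P(|F(z)-1|>1/2)\le C\Theta^{2n}$. Take $y=x$ in (4) and apply (5) and Cauchy–Schwarz:

$$
\int_{\mathcal T}|\rho-\tilde\rho|\,d\gamma\le\mathbb E\big[1_{\mathcal T}(Z)\,(|F(z)|+2)\,1\{|F(z)-1|>1/2\}\big]\le C\Theta^n.
$$

For $x\notin\mathcal T$, take $y$ to be a nearest point of $\mathcal T$. Then (4) and (5) give $|\rho(x)|\le2e^{\operatorname{dist}(x,\mathcal T)^2/2}$. Write $\gamma(\mathcal T)=\Phi(t_0)$, where $t_0\ge1$ if $\Theta_0$ is small. Since $1-\Phi(t_0+t)\le\gamma(\mathcal T^c)e^{-t_0t-t^2/2}$, fact (F4) yields

$$
\int_{\mathcal T^c}e^{\operatorname{dist}(x,\mathcal T)^2/2}\,d\gamma\le\gamma(\mathcal T^c)\Big(1+\int_0^\infty te^{-t_0t}dt\Big)\le2\gamma(\mathcal T^c).
$$

Together with $0\le\tilde\rho\le2$, this proves the lemma. ∎

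The lemma applies in infinite dimension too, because $F$ depends only on the projection onto the span of the $a_k$.

### A.2. Analysis of Algorithm 1

**Proposition 6.** *Let $(y_k)_{k\ge1}$ be adapted to a filtration $(\mathcal G_k)_{k\ge0}$, with conditional expectations $\mathbb E_k$. Let $c\in H$ and the finite-rank operator $\hat\Gamma\succeq0$ be $\mathcal G_0$-measurable. Suppose that:*

*(a) $|y_k|+|\hat\Gamma|\prec1$ and $c\prec(bq)^{-1/2}$;*

*(b) $\mathbb E_{k-1}y_k-c\prec T^{-n}$ for every $n$;*

*(c) $\mathbb E_{k-1}y_k^{\otimes2}-\hat\Gamma\prec1/b$;*

*(d) $|\mathbb E_{k-1}y_k^{\otimes3}|+|\mathbb E_{k-1}[|y_k|^2y_k]|\prec b^{-1/2}$.*

*Then, jointly with $\mathcal G_0$, the path $Y$ is at negligible total variation distance from a conditional Brownian motion with drift $\sqrt Kc$ and covariance $\hat V$. For each $\delta>0$, outside an event of negligible probability,*

$$
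\sup_{s\le1}\Big\|Y(s)-s\sqrt Kc-K^{-1/2}\sum_{k\le sK}(y_k-c)\Big\|_B\le T^\delta\sqrt\eta. \tag{6}
$$

*Proof.* **Step 1: regular indices.** For the analysis, define $a_k$ for all $k\le N$, even if $N>\bar K$. Call $m\le N$ *regular* if

$$
\sum_{k\le m}a_k^{\otimes2}\preceq D-2I\quad\text{and}\quad\Theta(a_1,\dots,a_m)\le1/q.
$$

The index $0$ is regular. Condition on the arrival times, split each summand into its conditional mean and a martingale difference, and use (F1) and $|\varphi|^2=J+1\prec1$. Uniformly in $m\le\min(N,2K)$,

$$
\Theta(a_1,\dots,a_m)\prec(K\eta)^{-3/2}(Kb^{-1/2}+K^{1/2})+K(K\eta)^{-2}\asymp q^{-3/2}.
$$

In the same way, on $\{N\le2K\}$,

$$
Q-(K\eta)^{-1}\sum_{k\le N}\varphi(\tau_k)^{\otimes2}\otimes\hat\Gamma\prec(K\eta)^{-1}(K/b+K^{1/2})\asymp1/q.
$$

Given $N$, the unordered arrivals are i.i.d. uniform. Also $N-K\prec\sqrt K$ and $\int\varphi^{\otimes2}=\operatorname{diag}(1/\lambda_j)$. So the subtracted operator differs from $D-3I$ by a term $\prec\eta^{-1}K^{-1/2}\asymp1/q$. Finally, $\bar K-K\asymp q\sqrt K$.

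Let $\mathcal E$ be the event that $N\le\bar K$, that $D-4I\preceq Q\preceq D-2I$, and that every $m\le N$ is regular. We have shown that $\mathbb P(\mathcal E^c)$ is negligible.

**Step 2: interpolation.** For a signed measure $M$, define $(\nabla_hM)(f)=\frac d{dt}\big|_{t=0}\int f(x+th)\,M(dx)$. Put

$$
\bar a(s)=(K\eta)^{-1/2}\varphi(s)\otimes c,\qquad\theta_s=K\int_s^1\bar a,\qquad M_s=\prod_{\tau_k\le s}(1+\nabla_{a_k})\,N(\theta_s,D).
$$

Thus $M_0=N(\theta_0,D)$. Let $A_s,Q_s,\rho_s$ be formed from the arrivals up to time $s$. If their number is regular, comparing Fourier transforms gives

$$
M_s=N(\theta_s+A_s,\ D-Q_s-I)*(\rho_s\gamma). \tag{7}
$$

The Gaussian factor has covariance at least $I$. By Lemma 5, $M_s$ then has variation norm at most $2$, and $\nabla_hM_s$ has variation norm at most $2|h|$.

Let $\sigma=\tau_m$ for the first irregular $m$, and $\sigma=1$ if there is none. Fix a measurable $f$ with $|f|\le1$, which may also depend on $\mathcal G_0$. Define $\Xi_s$ by $\langle h,\Xi_s\rangle=(\nabla_hM_{s-})(f)$. Then $|\Xi_s|\le2$ for $s\le\sigma$. Adding the jumps of $M_s(f)$ and integrating between them,

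$$
M_\sigma(f)-M_0(f)=\sum_{\tau_k\le\sigma}\langle a_k-\bar a(\tau_k),\Xi_{\tau_k}\rangle+\Big\{\sum_{\tau_k\le\sigma}\langle\bar a(\tau_k),\Xi_{\tau_k}\rangle-K\int_0^\sigma\langle\bar a(s),\Xi_s\rangle\,ds\Big\}.
$$

Given all the data, $\Xi_s1\{s\le\sigma\}$ is predictable for the Poisson process. The term in braces therefore has mean zero.

Given all the arrivals, $\Xi_{\tau_k}1\{\tau_k\le\sigma\}$ is $\mathcal G_{k-1}$-measurable. The first sum therefore has mean of absolute value at most

$$
2K(K\eta)^{-1/2}\sqrt{J+1}\,\sup_k\mathbb E|\mathbb E_{k-1}y_k-c|,
$$

which is negligible by (b).

Moreover, $|M_\sigma(f)|\le2+2\max_{k\le N}|a_k|$, whose second moment is polynomially bounded. By Cauchy–Schwarz, the contribution of $\mathcal E^c$ is negligible. Hence $\mathbb E[M_1(f)1_{\mathcal E}]-\mathbb EM_0(f)$ is negligible, uniformly in $f$.

**Step 3: the law of the output.** On $\mathcal E$, Lemma 5 shows that each trial succeeds with probability $\frac12\int\tilde\rho\,d\gamma\ge1/4$. So all $q$ trials fail with negligible probability. The accepted $Z$ has law proportional to $\tilde\rho\gamma$.

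Since $\theta_1=0$, Lemma 5 and (7) show that the conditional law of $\zeta$ is negligibly far from $M_1$. By Step 2, jointly with $\mathcal G_0$, the law of $\zeta$ is negligibly far from $M_0$.

Under $M_0$, the $\chi_j$ are independent Gaussian vectors with covariance $\hat V$. The mean is $\sqrt Kc$ for $j=0$ and zero otherwise. Step 4 of the algorithm is then Lévy's construction of Brownian motion. This proves the first assertion.

**Step 4: the distance.** We write $\lesssim$ for bounds that hold up to any factor $T^\delta$ outside an event of negligible probability. On $\mathcal E$, the accepted $Z$ has density at most $4$ relative to $\gamma$, and $Z''$ has covariance at most $3I$. By (F3), $\max_j\|\zeta_j-A_j\|_B\lesssim1$.

The difference $\chi_j-\sqrt{\eta\lambda_j}\,\zeta_j$ vanishes for $j=0$. For other $j$, under $M_0$, it is centered Gaussian with covariance

$$
\big\{\hat V^{1/2}-(\hat\Gamma+3\eta\lambda_jI)^{1/2}\big\}^2\preceq3\eta\lambda_jI.
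$$

By Step 3 and (F3), therefore,

$$
\Big\|\chi_j-K^{-1/2}\sum_{k\le N}h_j(\tau_k)y_k\Big\|_B\lesssim\sqrt{\eta\lambda_j}.
$$

At a grid point $s$, we have $\sum_jh_j(\tau)\int_0^sh_j=1\{\tau<s\}$. At most $J+1$ of the integrals are nonzero, and each is bounded by $\lambda_j^{-1/2}$. With $N(s)$ the number of arrivals before $s$, it follows that

$$
\Big\|Y(s)-K^{-1/2}\sum_{k\le N(s)}y_k\Big\|_B\lesssim\sqrt\eta.
$$

Now $N(s)-sK\prec\sqrt K\asymp\eta K/q$, and $c\prec\sqrt\eta$. By (b) and (F1), every sum of $y_k-c$ over $O(\eta K)$ consecutive indices in $[1,2K]$ is $\prec\sqrt{\eta K}$. This gives (6) at the grid points.

Grid cells have length at most $\eta$. On each cell, the partial sums in (6) oscillate by $\lesssim\sqrt\eta$, by the same bound. So does $Y(s)-s\sqrt Kc$, by Step 3, Doob's inequality and (F3). ∎

### A.3. Proof of Theorem 1

Write $\tilde X_t=X_t-\mu$ and $\mathcal F_t=\mathcal D_{-\infty}^t$.

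**Lemma 7.** *Let $L$ be a fixed multilinear map of norm at most one, with values in a Hilbert space. Let $U=L(\tilde X_{t_1},\dots,\tilde X_{t_i})$, where all $t_j\ge t+m$ and $m\ge1$. Then $\|\mathbb E[U\mid\mathcal F_t]-\mathbb EU\|_n\le Cm^{-n}$ for every $n$.*

*Proof.* We may assume $m\ge2$. Form $U'$ by replacing each $\tilde X_{t_j}$ with its conditional expectation given $\mathcal D_{t_j-\lfloor m/2\rfloor}^{t_j}$. Assumptions 1 and 2, interpolation and Hölder's inequality give $\|U-U'\|_n\le Cm^{-n}$. By (F2) and duality, $\|\mathbb E[U'\mid\mathcal F_t]-\mathbb EU'\|_n\le C\alpha(\lfloor m/2\rfloor)^{1/(2n)}\|U'\|_{2n}$. ∎

**Sums.** Let $U_t$ be centered and $\mathcal F_t$-measurable, with summable conditional means as in the next display. Expand it as $\sum_{i\ge0}(\mathbb E[U_t\mid\mathcal F_{t-i}]-\mathbb E[U_t\mid\mathcal F_{t-i-1}])$ and apply (F1) for each $i$. For deterministic weights,

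$$
\Big\|\sum_tw_tU_t\Big\|_n\le C\Big(\sum_tw_t^2\Big)^{1/2}\sum_{i\ge0}\sup_t\|\mathbb E[U_t\mid\mathcal F_{t-i}]\|_n. \tag{8}
$$

By Lemma 7, the last sum is $O(1)$ for $U_t=\tilde X_t$. It is $O(m+1)$ for the centered lag-$m$ product $\tilde X_{t-m}\otimes\tilde X_t$. The autocovariances decay faster than every power of the lag.

In $\hat\Sigma$, the truncation bias is thus negligible. Centering and end effects contribute $\prec\ell/n_0$. Taking the positive part does not increase the Hilbert–Schmidt distance to $\Sigma$. Hence

$$
\|\hat\mu-\mu\|_n\le Cn_0^{-1/2},\qquad\hat\Sigma-\Sigma\prec\ell^2n_0^{-1/2}\asymp1/b. \tag{9}
$$

**Third moments.** Let $L$ be trilinear of norm at most one, and let $t_1\le t_2\le t_3$. If $t_3-t_2\ge t_2-t_1$, condition on $\mathcal F_{t_2}$. Otherwise, for a unit vector $v$, write $\langle v,L(x,y,z)\rangle=\langle x,L_v(y,z)\rangle$ and condition on $\mathcal F_{t_1}$. In both cases Lemma 7 gives

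$$
|\mathbb EL(\tilde X_{t_1},\tilde X_{t_2},\tilde X_{t_3})|\le C(1+t_3-t_1)^{-3}.
$$

The sum of these bounds over a block is $O(b)$.

**Blocks.** Let $\mathcal G_k$ be $\mathcal F_t$ at the end of block $k$, and $\mathcal G_0=\mathcal F_{n_0}$. Put $u_k=\sqrt b(\bar X_k-\mu)$, so that $u_k\prec1$ by (8). Let $u,u',u''$ be sums of $\tilde X_t$ over subintervals of block $k$, divided by $\sqrt b$. A gap of length $q$ precedes the block. Lemma 7 and the preceding bounds therefore give, for every $n$,

$$
\mathbb E_{k-1}u\prec T^{-n},\qquad\mathbb E_{k-1}u_k^{\otimes2}-\Sigma\prec1/b,\qquad\mathbb E_{k-1}L(u,u',u'')\prec b^{-1/2}. \tag{10}
$$

The union of the first $\lfloor sK\rfloor$ blocks differs from $\{1,\dots,\lfloor sT\rfloor\}$ in $O(\eta T)$ indices. Since $\omega=1+O(\eta)$, inequality (8) gives

$$
(\omega/K)^{1/2}\sum_{k\le sK}u_k-T^{-1/2}\sum_{t\le sT}\tilde X_t\prec\sqrt\eta. \tag{11}
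$$

**Conclusion.** The inputs (1) are $y_k=\sqrt\omega\,u_k+c$, with $c=(T/K)^{1/2}(\mu-\hat\mu)\prec(bq)^{-1/2}$. Conditions (a)–(d) follow from (9) and (10). For (d), take $L(x,y,z)=x\otimes y\otimes z$ and $L(x,y,z)=\langle x,y\rangle z$.

Proposition 6 gives the conditional Brownian law of $W$, with drift $\hat\mu+(K/T)^{1/2}c=\mu$. Bounds (6) and (11) give $\max_t\|W(t)-S_t\|_B\lesssim\sqrt{\eta T}\asymp T^{1/3+\epsilon/4}$. Finally, $\|\hat V-\Sigma\|\prec\eta\asymp T^{-1/3+\epsilon/2}$. ∎

### A.4. Proof of Theorem 2

Draw $\log\mu$ uniformly on $[0,1]$. With $\bar X=S_T/T$, put

$$
\xi=\bar X/\mu,\qquad Z=\sqrt T(\xi-1),\qquad d=\frac{W(T)-S_T}{\sqrt T\,\bar X},\qquad v=\frac{\hat V}{\bar X^2}.
$$

The proportions $(X_t/S_T)_t$ are independent of $(\mu,\xi)$. Given $\xi$, the variable $\log\bar X$ is uniform on $[\log\xi,1+\log\xi]$. The pair $(d,v)$ is generated from $\bar X$, the proportions and independent randomness. Consequently:

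(∗) The law of $(\xi,d,v)$ is within $\mathbb E|\log\xi|=O(T^{-1/2})$, in total variation, of a law under which $\xi$ has the same distribution and is independent of $(d,v)$.

Define

$$
R=\frac{W(T)-T\mu}{\sqrt T\mu}=Z+\xi d,\qquad U=\frac{\hat V}{\mu^2}=\xi^2v.
$$

Up to total variation $\Delta_T$, the conditional law of $R$ given $U$ is $N(0,U)$. Also $\mathbb Ee^{itZ}=e^{-it\sqrt T}(1-it/\sqrt T)^{-T}$, so

$$
\mathbb Ee^{itZ}=e^{-t^2/2}\Big(1-\frac{it^3}{3\sqrt T}\Big)+O(1/T). \tag{12}
$$

This holds locally uniformly in $t$, and also after differentiation in $t$.

**Part (i).** Let $f(z)=2e^{1/2}\sin z-e^2\sin2z$. It is odd and bounded, so $\mathbb Ef(R)=O(\Delta_T)$. By (12), $\mathbb Ef(Z)=2T^{-1/2}+O(1/T)$, while $\mathbb Ef'(Z)$ and $\mathbb Ef''(Z)$ are $O(T^{-1/2})$.

Let $\bar d$ be $d$ clipped to $[-d_0,d_0]$, where $d_0=2cT^{-1/6}$. Let $\pi$ be the supremum of probabilities in the statement. Then $\mathbb P(d\ne\bar d)\le\pi+\mathbb P(\bar X<1/2)$, and the last term is negligible. Taylor's formula and (∗) give

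$$
\mathbb Ef(Z+\xi\bar d)=\mathbb Ef(Z)+\mathbb E[\bar df'(Z)]+\tfrac12\mathbb E[\bar d^2f''(Z)]+O(d_0T^{-1/2}+d_0^3)=\mathbb Ef(Z)+O(d_0T^{-1/2}+d_0^3).
$$

Thus $2T^{-1/2}\le C(\Delta_T+\pi+c^3T^{-1/2})+o(T^{-1/2})$. A small absolute $c$ gives the claim.

**Part (ii).** Suppose that the conclusion fails. By dominated convergence, $u=T^{1/3}(U-1)\to0$ in probability under the prior. Put $u_0=T^{1/3}(v-1)$ and $\kappa=2T^{-1/6}$. Then $u_0\to0$ in probability too. We work under the product law of (∗), at a cost $o(\kappa^2)$.

Let $h$ be smooth and supported in $[-1,1]$. Conditional normality and $\mathbb E|uh(u)|\to0$ give

$$
\mathbb E[e^{iR}h(u)]=\mathbb E[e^{-U/2}h(u)]+o(\kappa^2)=e^{-1/2}\mathbb Eh(u)+o(\kappa^2).
$$

We may discard the events $\{|Z|>\log T\}$ and $\{U\le2,\ |R|>\log T\}$, which have probability $o(\kappa^2)$. On the remainder, both $h(u)$ and $h(u_0+\kappa Z)$ vanish unless $|u_0|\le2$. In that case $|d|\le3\log T$, and

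$$
|u-u_0-\kappa Z|+|R-Z-d|=O(T^{-1/2}\log^2T).
$$

So we may replace $(R,u)$ by $(Z+d,u_0+\kappa Z)$. Expand in $\kappa$ and use independence. By (12), $\mathbb Ee^{iZ}$, $\mathbb E[Ze^{iZ}]$ and $\mathbb E[Z^2e^{iZ}]$ equal $e^{-1/2}$, $ie^{-1/2}$ and $0$, up to $O(T^{-1/2})$. We obtain

$$
\mathbb E\big[e^{id}(h+i\kappa h')(u_0)\big]=\mathbb E\big[(h+\tfrac12\kappa^2h'')(u_0)\big]+o(\kappa^2).
$$

Subtract $i\kappa$ times the same identity for $h'$, and take real parts:

$$
\mathbb E[(1-\cos d)h(u_0)]=\kappa^2\,\mathbb E[(\cos d-\tfrac12)h''(u_0)]+o(\kappa^2).
$$

Choose $h\ge0$ with $h(0)=1$ and $h''(0)<0$. The identity first shows that $\mathbb E(1-\cos d)\to0$. Its right side is then $\frac12\kappa^2h''(0)+o(\kappa^2)$, which is negative. Its left side is nonnegative, a contradiction. ∎

### A.5. Proof of Theorem 3

Let $e_0=|\hat\mu-\mu|$. We work on the $\mathcal G_0$-event $\{e_0+|\hat\Sigma-\Sigma|\le T^{-1/4}\}$, whose complement has negligible probability by (9). Off this event we set $y_k$, $c$ and $\hat\Gamma$ to zero in the analysis.

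**The drift.** Since $|\hat\mu(\tilde\beta)|\le|\hat\mu(\beta_0)|\le Ce_0$, Assumption 3 gives

$$
|\tilde\beta-\beta_0|+|\mathcal J\mu-P^*|\le Ce_0.
$$

It follows that $|\hat\Omega-\Omega|+|\hat\Lambda-\Lambda|\prec1/b$, and that $\hat\Lambda$ and $\hat\Gamma^{-1}$ are bounded.

We have $\hat\Lambda P^*(x)=x+O(|x|^2)$. By the implicit function theorem, $\Psi$ is defined, with bounded derivatives up to order $\nu+1$, on a neighborhood of $P^*$ of fixed radius.

Because $\mu(\beta_0)=0$, Taylor's theorem gives $|(\mathcal J\mu)(\beta_0-\tilde\beta)|\le Ce_0^{\nu+1}$. Near zero, the derivative of $\hat\Lambda\mathcal J\mu$ is within $1/2$ of the identity. Hence $|\Psi(\mathcal J\mu)-(\beta_0-\tilde\beta)|\le Ce_0^{\nu+1}$. Define

$$
\vartheta=\tilde\beta+\sum_{i=1}^\nu\Psi_i[\mathcal J\mu-P^*,\dots,\mathcal J\mu-P^*],\qquad c=(T/K)^{1/2}(\vartheta-\tilde\beta).
$$

Then $|\vartheta-\beta_0|\le Ce_0^{\nu+1}$ and $c\prec(bq)^{-1/2}$.

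**Conditions (a)–(d).** Put $u_{k,i}=\sqrt b(\bar X_{k,i}-\mu)$ and expand (3) around $\mathcal J\mu$. Each term of $y_k-c$ is linear in its last $u$-factor. A gap of length at least $q$ separates that factor from $\mathcal G_{k-1}$ and from the other factors. Lemma 7 then gives (b).

Since $e_0\prec1/b$, the expansion reads

$$
y_k-c=\sqrt\omega\big\{-\hat\Lambda u_k(\tilde\beta)+b^{-1/2}\Psi_2[\mathcal Ju_{k,1},\mathcal Ju_{k,2}]\big\}+r_k,\qquad r_k\prec1/b. \tag{13}
$$

The quadratic term is absent if $\nu=1$. The maps $\mathcal J$, $\hat\Lambda$ and $\Psi_2$ are bounded and $\mathcal G_0$-measurable, with finite-dimensional ranges. So (10) applies after composing with them.

The linear term of (13) has conditional second moment $\hat\Gamma$, up to a term $\prec1/b$. Its cross moment with the quadratic term is $b^{-1/2}$ times a third moment, hence $\prec1/b$. All other contributions to $\mathbb E_{k-1}y_k^{\otimes2}$ are also $\prec1/b$. This proves (c). Conditions (a) and (d) follow from (10) and (13).

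**Conclusion.** By Proposition 6, $\beta^*$ is conditionally $N(\vartheta,\hat V/T)$, up to a negligible error. Replacing $\vartheta$ by $\beta_0$ costs at most

$$
C\sqrt T\,\mathbb Ee_0^{\nu+1}=O(T^{1/2-(\nu+1)/3})=O(T^{-(2\nu-1)/6})
$$

in total variation. Also $\|\hat V-V_0\|\prec\eta$.

The nonlinear part of (13) is $\prec b^{-1/2}$ and has negligible conditional mean. By (F1), its sum over $k\le K$, divided by $\sqrt K$, is $\prec b^{-1/2}$. Thus (6) and (11) give

$$
\Big|\sqrt T(\beta^*-\vartheta)+\hat\Lambda T^{-1/2}\sum_{t\le T}\tilde X_t(\tilde\beta)\Big|\lesssim\sqrt\eta.
$$

Replacing $(\vartheta,\hat\Lambda,\tilde\beta)$ by $(\beta_0,\Lambda,\beta_0)$ changes the left side by a term $\prec T^{-1/6}$. Since $\tilde X_t(\beta_0)=g_t(\beta_0)$, the proof is complete. ∎
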